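\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\frI}{\mathfrak{I}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\CFK}{\mathcal{CFK}}
\newcommand{\CFL}{\mathcal{CFL}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dl}{\underline{d}}
\newcommand{\du}{\overline{d}}
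\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

\title{Two-torsion in the homology cobordism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct integer homology 3-spheres which admit orientation-reversing diffeomorphisms and whose involutive correction terms are nonzero. Consequently the integer homology cobordism group contains a subgroup $(\Z/2)^\infty$. We also settle two questions of Hendricks, Stoffregen and Zemke on symmetric splices: their vanishing theorem holds for all amphichiral knots in $S^3$, and it fails for knots in general homology spheres.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Oriented integer homology 3-spheres, taken up to smooth homology cobordism, form an abelian group $\Theta^3_\Z$. Much is known about its elements of infinite order. Furuta \cite{Furuta} and Fintushel--Stern \cite{FS} found a subgroup $\Z^\infty$, and Dai--Hom--Stoffregen--Truong \cite{DHST} found a summand $\Z^\infty$. Whether $\Theta^3_\Z$ has torsion is a long-standing question; see the surveys \cite{ManICM,HomICM,Savk}. The results so far have been restrictions, the best known being Manolescu's theorem that an element of order two has Rokhlin invariant zero \cite{ManTri}.

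A homology sphere with an orientation-reversing diffeomorphism has order at most two, so one would like an invariant which is nonzero on such a manifold. Involutive Heegaard Floer homology \cite{HM,HMZ} provides a homomorphism $Y\mapsto[(\CF^-(Y),\iota)]$ from $\Theta^3_\Z$ to the group $\frI$ of iota-complexes modulo local equivalence, and numerical invariants $\dl\le d\le\du$ which factor through it. Hendricks, Stoffregen and Zemke \cite{HSZ} tested this homomorphism on two families of splices of knots with orientation-reversing symmetries. In a \emph{Type-1} splice the symmetry exchanges the two knot exteriors, and in a \emph{Type-2} splice it preserves each of them. They proved that Type-1 splices are locally trivial, as are Type-2 splices of knots in $S^3$ whose knot Floer complexes are locally trivial. They asked whether the hypotheses in the second statement can be removed \cite[Remark~1.2]{HSZ}.

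The strongest conceivable extension of their theorem would say that every homology sphere with an orientation-reversing diffeomorphism is locally trivial. Our main result is that this is false.

\begin{thm}\label{thm:main}
There are integer homology 3-spheres $\Sigma_1,\Sigma_2,\dots$ and a constant $C$ such that for every $N$:
\begin{enumerate}
\item $\Sigma_N$ admits an orientation-reversing diffeomorphism of order four;
\item $\dl(\Sigma_N)\le C-N/2$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
For all large $N$, the manifold $\Sigma_N$ has order two in $\Theta^3_\Z$. The group $\Theta^3_\Z$ contains a subgroup isomorphic to $\bigoplus_{\mathbb N}\Z/2$ which injects into $\frI$.
\end{cor}

\begin{rem}\leavevmode
\begin{enumerate}
\item Since $\dl$ is invariant under spin rational homology cobordism, the same subgroup injects into the $\Z/2$-homology cobordism group. It is invisible to the almost local equivalence group of \cite{DHST}, which is totally ordered and so has no torsion.
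\item The constant $C$ is determined by the Floer homology of a few fixed 3-manifolds, but we do not compute it. We do not know whether our subgroup is a summand, or whether $\Theta^3_\Z$ has torsion of order greater than two.
\end{enumerate}
\end{rem}

The manifold $\Sigma_N$ is $(-1,+1,-1,+1)$-surgery on a link whose four components are permuted cyclically by a rotary reflection of $S^3$. The main input to Theorem~\ref{thm:main} is the following inequality, which bounds an involutive invariant by an ordinary correction term. Here $A_s(K)$ is the homology of the usual large surgery complex of $K$.

\begin{prop}\label{prop:swap}
Let $K_1\cup K_2\subset S^3$ have linking number zero, and suppose that $U^r$ annihilates the torsion submodule of $A_s(K_1)$ for every $s$. Then for all large odd $p$,
\[
\dl\big(S^3_{-1,+1}(K_1\cup K_2)\big)\le d\big(S^3_{p,-1}(K_1\cup K_2)\big)-\frac{p-1}{4}+2r,
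\]
where $d$ is taken in the spin structure.
\end{prop}

The rest of the argument goes as follows. Our link is assembled from many copies of a fixed two-bridge link $W$ and a fixed torus knot $T$. We introduce three local moves which trade copies of $W$ for copies of $T$, and bound their effect on $d$. The maps associated to the moves need not commute with $\iota$. They do commute with it after multiplication by a fixed power of $U$, and this power does not grow under composition. Thus any sequence of moves satisfies the same bound for $\dl$ as for $d$, up to a single additive constant. One sequence of moves splits off two of the four components, after which Proposition~\ref{prop:swap} applies. A second sequence reduces the problem to estimating $V_0$ of a knot. The estimate comes out in our favor because a cable with even winding number can have large $V_0$, although its involutive invariant $\overline V_0$ does not depend on the companion \cite{HMal}.

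Several of the tools have precedents. Our moves are string link infections \cite{CFT}, and we study them with the standard infection cobordism \cite{CHL}. Related cobordisms were applied to correction terms of splices in \cite{KLT,HSZ}. The absence of accumulated error is similar in spirit to Stoffregen's theorem that the Manolescu invariants of an iterated connected sum stay within bounded distance of the Fr{\o}yshov invariant \cite{Sto}.

\subsection{Splices and involutions}

We also answer both questions from \cite{HSZ}.

\begin{thm}\label{thm:splices}\leavevmode
\begin{enumerate}
\item Every Type-2 symmetric splice of two knots in $S^3$ bounds a spin rational homology ball, and so has locally trivial iota-complex.
\item There are Type-2 symmetric splices of knots in integer homology spheres whose iota-complexes are not locally trivial.
\end{enumerate}
\end{thm}

Part (1) is a short consequence of the theorem of Di Prisa, Lee and \c{S}avk that negative amphichiral knots are rationally slice \cite{DLS}. In part (2) the nontriviality is inherited from an ambient manifold $\Sigma_N$. Finally, a variant of Kawauchi's construction \cite{Kaw} shows that the order of the symmetry in Theorem~\ref{thm:main} cannot be lowered.

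\begin{prop}\label{prop:involution}
An integer homology sphere with a smooth orientation-reversing involution has locally trivial iota-complex.
\end{prop}

\subsection*{Organization}
Section~\ref{sec:links} constructs $\Sigma_N$ and describes the two sequences of moves. Section~\ref{sec:floer} collects the Floer theory we need and carries out the computations for $W$ and $T$. Section~\ref{sec:ineq} estimates the effect of a move and proves Proposition~\ref{prop:swap}. The remaining proofs are in Section~\ref{sec:proofs}.

\section{Symmetric links}\label{sec:links}

We write $O$ for the unknot, $mK$ for the mirror of $K$, and $K_{p,q}$ for the cable of $K$ with winding number $p$. For $a\geq 0$, we write $aK$ and $-aK$ for the connected sums of $a$ copies of $K$ and of $mK$. Throughout the paper,
\[
n=11,\qquad T=T_{2,2n+1},\qquad W=b(4n^2+4n,-2n-1).
\]
Here $W$ is a two-bridge link with unknotted components and linking number zero. Its chirality is the one for which it is an L-space link \cite[Theorem~3.8]{LiuY}. (For $n=1$ these would be the right-handed trefoil and the Whitehead link.)

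\subsection{Blocks and moves}

\begin{define}
A \emph{block} is a two-strand string link $B$ in $D=D^2\times[0,1]$ with linking number zero. We denote its exterior by $E(B)$. The block $[J,J']$ is obtained from the trivial block by tying local knots $J$ and $J'$ into its strands.
\end{define}

The zero framings of the strands identify the surfaces $\partial E(B)$ with one another. Each $E(B)$ has the homology of a genus two handlebody, and the meridians form a basis of $H_1(E(B))$. The map $H_1(\partial E(B))\to H_1(E(B))=\Z^2$ is independent of $B$.

Two blocks $B,B'$ combine to form a two-component link $\Lambda(B,B')$ in $S^3=-D\cup D$. Gluing their exteriors along the four-holed spheres gives the exterior of this link, and gluing the remaining annuli fills it along the longitudes. Thus
\[
Z(B,B'):=-E(B)\cup_\partial E(B')\cong S^3_{0,0}(\Lambda(B,B')).
\]

Fix a block whose closure is $W$, and call it $W$ as well. Its mirror $mW$ is obtained by reflecting $D^2$ in the line through the two marked points.

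\begin{define}\label{def:moves}
A \emph{move} is one of the following replacements $B\to B'$. Each move is assigned a \emph{cost}.
\[
\begin{array}{c|l|l|c}
 & B\to B' & \Lambda(B,B') & \text{cost}\\ \hline
\text{(M1)} & W\to[O,O] & mW & 0\\
\text{(M2)} & [T,O]\to W\ \text{ or }\ mW\to[mT,O] & W\text{ with $mT$ in one component} & 0\\
\text{(M3)} & W\to[T,T] & mW\text{ with $T$ in each component} & n+1
\end{array}
\]
In (M2) we also allow the local knot to lie on the second strand.
\end{define}

\subsection{The manifolds $\Sigma_N$}

View $S^3$ as $(\mathbb C\times\R)\cup\{\infty\}$ and let $g(z,t)=(iz,-t)$. This map has order four and reverses orientation. It generates a free action away from the axis $z=0$. Indices $j$ are taken modulo $4$.

Choose disjoint balls $\Omega_1,\dots,\Omega_4$ with $g(\Omega_j)=\Omega_{j+1}$. In $\Omega_1$ take a planar graph $\Gamma_1$ consisting of two loops $u_1,e_1$ joined by an edge. In a thin neighborhood of $\Gamma_1$, let $L_1$ be the connected sum, along the edge, of $u_1$ and the $(4,-1)$-cable of $e_1$. Define $\Gamma_j,u_j,e_j,L_j$ by applying powers of $g$. Then $L_j$ is the sum of $u_j$ and the $(4,(-1)^j)$-cable of $e_j$. Put $\Gamma=\bigcup\Gamma_j$.

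Let $x$ and $y$ be loops in different components of $\Gamma$. A neighborhood of an arc from $x$ to $y$ is a copy of $D$ meeting $\Gamma$ in the trivial block. We may replace that block by a block $B$, carrying along the neighborhood of $\Gamma$, and the link inside it, by means of the zero framings. We denote this insertion by $B(x,y)$. Similarly, $T(x)$ means tying a local knot $T$ into $x$ inside the relevant ball $\Omega_j$. An insertion of $[J,J']$ is isotopic to a pair of such local knots, wherever the arc lies.

We record collections of disjoint insertions as formal sums, in which a negative coefficient indicates the mirror. Let $L(N)=L_1\cup\dots\cup L_4$ be the link given by
\begin{equation}\label{eq:link}
N\sum_{j=1}^4(-1)^{j+1}\Big(T(u_j)+2\,T(e_j)-W(u_j,u_{j+1})+2\,W(e_j,e_{j+1})\Big).
\end{equation}
To position the insertions, first make those with $j=1$, using arcs which miss $\Omega_3\cup\Omega_4$ and the axis. By general position we may assume that all the $g$-translates of these insertions are disjoint. The translates are the insertions with $j=2,3,4$; the signs alternate because $g$ reverses orientation. Any such choice of arcs will do.

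\begin{define}
$\Sigma_N$ is the result of surgery on $L(N)$ with framing $(-1)^j$ on $L_j$.
\end{define}

\begin{lem}\label{lem:symmetry}
$\Sigma_N$ is an integer homology sphere with an orientation-reversing diffeomorphism of order four.
\end{lem}

\begin{proof}
Insertions preserve linking numbers, so the linking matrix is diagonal with entries $\pm1$. The map $g$ sends $L_j$ to $L_{j+1}$ and negates framings, so it respects the surgery slopes. It therefore extends over the four surgery solid tori, permuting them cyclically.
\end{proof}

Insertions also preserve Seifert framings. Hence, for a given inserted block $B$, any surgery on the link has the form $M\cup E(B)$, and a move $B\to B'$ changes it to $M\cup E(B')$ without changing the surgery coefficients.

\subsection{Two sequences of moves}

\begin{lem}\label{lem:moves}
There is a link $K_1\cup K_2$ with linking number zero and $K_1=2NT$ such that the following hold.
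\begin{enumerate}
\item Moves of total cost $(n+1)N$ change $L(N)$ into a link concordant to the split union
\[
(K_1\cup K_2)\ \sqcup\ O\ \sqcup\ (-4NT)_{4,1}.
\]
\item Moves of total cost $4(n+1)N$ change $K_1\cup K_2$ into a link concordant to the split union
\[
\big(2NT\,\#\,(4NT)_{4,-1}\big)\ \sqcup\ O.
\]
\end{enumerate}
The components are listed in order.
\end{lem}

\begin{proof}
Written out, \eqref{eq:link} is $N$ times
\begin{align*}
&\phantom{{}+{}}T(u_1)+2T(e_1)-W(u_1,u_2)+2W(e_1,e_2)\\
&-T(u_2)-2T(e_2)+W(u_2,u_3)-2W(e_2,e_3)\\
&+T(u_3)+2T(e_3)-W(u_3,u_4)+2W(e_3,e_4)\\
&-T(u_4)-2T(e_4)+W(u_4,u_1)-2W(e_4,e_1).
\end{align*}
Perform each of the following $N$ times:
\[
\begin{array}{rcll}
W(u_2,u_3)&\to&0&\text{(M1)}\\
-2W(e_2,e_3)&\to&-2T(e_3)&\text{(M2)}\\
-W(u_3,u_4)&\to&-T(u_3)&\text{(M2)}\\
2W(e_3,e_4)&\to&0&\text{(M1)}\\
W(u_4,u_1)&\to&T(u_4)+T(u_1)&\text{(M3)}\\
-2W(e_4,e_1)&\to&-2T(e_4)&\text{(M2)}\\
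2T(e_1)&\to&2W(e_1,u_2)&\text{(M2)}.
\end{array}
\]
In the last line we use new arcs from the local knots on $e_1$ to $u_2$, chosen to miss $\Omega_3\cup\Omega_4$ and the other insertions. Since $T\#mT$ is slice, opposite local knots on a loop cancel up to concordance. What remains is $-4NT(e_4)$ together with
\begin{equation}\label{eq:two}
N\Big(2T(u_1)-T(u_2)-2T(e_2)-W(u_1,u_2)+2W(e_1,e_2)+2W(e_1,u_2)\Big).
\end{equation}
The third and fourth components now lie in $\Omega_3$ and $\Omega_4$, which miss the first two. They are $O$ and $(-4NT)_{4,1}$. Let $K_1\cup K_2$ be the link given by \eqref{eq:two}. Deleting either strand of $\pm W$ leaves a trivial arc, so $K_1=2NT$. This proves (1).

For (2), apply the following $N$ times to \eqref{eq:two}:
\[
\begin{array}{rcll}
-W(u_1,u_2)&\to&-T(u_2)&\text{(M2)}\\
2W(e_1,e_2)&\to&2T(e_1)+2T(e_2)&\text{(M3), twice}\\
2W(e_1,u_2)&\to&2T(e_1)+2T(u_2)&\text{(M3), twice}.
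\end{array}
\]
The local knots on $u_2$ and $e_2$ cancel, and we are left with $2NT(u_1)+4NT(e_1)$.
\end{proof}

\begin{rem}
The following heuristic, which is not used in any proof, explains \eqref{eq:link}. Give $L_j$ a coordinate $x_j\in\R/\Z$, and let $\|\cdot\|$ be the distance to $0$. Read $u_j$ as $2\|x_j\|$, $e_j$ as $2\|4x_j\|$, $T(x)$ as $x$, and $W(x,y)$ as $\min(x,y)$. Then \eqref{eq:link} models a multivariable Upsilon function of the link. The moves correspond to the inequalities $\min(x,y)\ge0$, $x\geq\min(x,y)$ and $\min(x,y)\geq x+y-1$ on $[0,1]^2$. Lemma~\ref{lem:moves} says that on $\{x_4=1/2\}$ the function is at least $N(2u_1+4e_1-5)$. This is positive at $x_1=\pm 3/8$.
\end{rem}

\section{Heegaard Floer invariants of 3-manifolds and links}\label{sec:floer}

We work over $\F=\Z/2$, and normalize gradings so that $1\in\HF^-(S^3)=\F[U]$ has grading $0$. All elements are homogeneous, and ``torsion'' in a Floer group means $U$-torsion. A $\Z/2$-homology sphere is always equipped with its unique spin structure. A 3-manifold with $H_1\cong\Z^2$ is equipped with its unique torsion $\Spin^c$ structure, which is self-conjugate.

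\subsection{Involutive invariants}

For a $\Z/2$-homology sphere $Y$, the invariant $d(Y)$ is the largest grading of a nontorsion $x\in\HF^-(Y)$. The invariant $\dl(Y)$ is the largest grading of a nontorsion $x$ with $\iota x=x$ \cite[Lemma~2.12]{HMZ}, and $\du(Y)=-\dl(-Y)$. They depend only on the local equivalence class of $(\CF^-(Y),\iota)$, and vanish when this class is trivial. We use the following facts.

\begin{enumerate}[label=(F\arabic*),leftmargin=1.2cm]
\item\label{F1} The map $F_{X,\frs}$ of a $\Spin^c$ cobordism has degree $(c_1(\frs)^2-2\chi(X)-3\sigma(X))/4$. These maps satisfy the composition law and diffeomorphism invariance, and $\iota F_{X,\frs}=F_{X,\bar\frs}\,\iota$. They vanish on $\gamma\cdot y$ whenever $\gamma$ is a class in $H_1$ of the incoming end which is null-homologous in $X$ \cite{OSTri,ZemGraph,HM}.
\item\label{F2} A negative definite cobordism with $b_1=0$ between rational homology spheres induces an isomorphism on $\HF^\infty$ \cite[proof of Theorem~9.6]{OSAbs}. In particular, a spin rational homology cobordism induces a local equivalence \cite{HM,HMZ}.
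\item\label{F3} For self-conjugate $\Spin^c$ structures, the K\"unneth map $\HF^-(Y)\otimes_{\F[U]}\HF^-(Y')\to\HF^-(Y\#Y')$ preserves gradings, respects the $H_1$-actions, and intertwines $\iota\otimes\iota$ with $\iota$. For homology spheres, $\dl(Y\#Y')\le\dl(Y)+\du(Y')$ \cite[Theorem~1.1 and Proposition~1.3]{HMZ}.
\item\label{F4} For every knot $J\subset S^3$ we have $\du(S^3_{+1}(J_{4,1}))=0$. Indeed, $\du(S^3_{+1}(K))=-2\overline V_0(K)$ by \cite[Proposition~1.7]{HHSZ}, and $\overline V_0(J_{p,q})=V_0(T_{p,q})$ for $p,q>0$ with $p$ even, by \cite[Theorem~1.1]{HMal}.
\end{enumerate}

\begin{define}
For an integer $c\geq0$, let $\dl_c(Y)$ be the largest grading of a nontorsion $x\in\HF^-(Y)$ such that $U^c(x+\iota x)=0$.
\end{define}

For such an $x$ the element $U^cx$ is fixed by $\iota$. Therefore
\begin{equation}\label{eq:dc}
\dl(Y)\le\dl_c(Y)\le\dl(Y)+2c.
\end{equation}

\subsection{The mapping cone}

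Let $K$ be a knot in an integer homology sphere $Y$. The groups $A_s(K)$, for $s\in\Z$, come with maps $v,h\colon A_s(K)\to\HF^-(Y)$ which are isomorphisms after inverting $U$. The map $v$ preserves the grading, and $h$ lowers it by $2s$. Let $d(A_0(K))$ be the largest grading of a nontorsion element of $A_0(K)$; for $Y=S^3$ this is $-2V_0(K)$. The large surgery formula gives
\begin{equation}\label{eq:large}
d(Y_p(K))=d(A_0(K))+\frac{p-1}4\qquad\text{for large odd }p.
\end{equation}

Let $P_s\colon\HF^-(Y)\to\HF^-(Y_{-1}(K))$ be the 2-handle map for the $\Spin^c$ structure whose Chern class evaluates to $2s+1$ on a fixed generator of $H_2$. It has degree $-s(s+1)$, and $\iota P_s=P_{-1-s}\iota$. For the appropriate choice of generator, the surgery formula \cite[Theorem~1.1]{OSInt}, in its minus version \cite{MO}, gives an exact sequence
\begin{equation}\label{eq:cone}
\bigoplus_sA_s(K)\xrightarrow{\ \cD\ }\bigoplus_s\HF^-(Y)\xrightarrow{\sum P_s}\HF^-(Y_{-1}(K))\longrightarrow\bigoplus_sA_s(K)\xrightarrow{\ \cD\ }\cdots
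\end{equation}
where $\cD(\alpha)_s=v(\alpha_s)+h(\alpha_{s+1})$. The maps are homogeneous once the $s$th summands are shifted by $-s(s+1)$. Only finitely many summands are then nonzero in each grading, so no completion is needed.

\subsection{Link Floer complexes}

Let $\Lambda$ be a two-component link with linking number zero. Its link Floer complex $\CFL(\Lambda)$ is a finitely generated free complex over $R=\F[U_1,V_1,U_2,V_2]$, with a Maslov grading $\gr$ and two Alexander gradings \cite{OSLinks,ZemSum}. The variable $U_j$ lowers $\gr$ by $2$ and the $j$th Alexander grading by $1$. The variable $V_j$ preserves $\gr$ and raises the $j$th Alexander grading by $1$. On homology $U_1V_1=U_2V_2$, and we call this action $U$. Write $-2H_\Lambda(\mathbf s)$ for the largest Maslov grading of a nontorsion class in Alexander grading $\mathbf s\in\Z^2$. The value $H_\Lambda(0,0)$ is determined by the correction term of a large surgery \cite{MO}, so it does not depend on the orientations of the components.

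Tying a knot $J$ into the $j$th component tensors $\CFL(\Lambda)$ with the knot complex $\CFK(J)$ over $\F[U_j,V_j]$. Mirroring a knot dualizes its complex. The complex $\CFL(m\Lambda)$ is $\Hom_R(\CFL(\Lambda),R)$ with Maslov grading lowered by one \cite{OSLinks,ZemSum}.

Set
\[
f=U_1V_1+U_2V_2,\qquad S=R/(f),\qquad\frm_j=(U_j,V_j),\qquad\frm=\frm_1+\frm_2 .
\]
The staircase complex $\CFK(T)$ is a free resolution of the ideal $(U_j,V_j)^n\subset\F[U_j,V_j]$. The link $W$ has Alexander polynomial
\[
\pm\sum_{|a+\frac12|+|b+\frac12|\le n}(-1)^{a+b}\,t_1^{a+\frac12}t_2^{b+\frac12}
\]
(see \cite[Section~4]{LiuB}). Since it is an L-space link, the formula of Gorsky and N\'emethi \cite{GN} gives
\[
H_W(s_1,s_2)=\max\Big(0,\Big\lceil\frac{n-|s_1|-|s_2|}2\Big\rceil\Big)+\sum_{j=1}^2\frac{|s_j|-s_j}2 .
\]
The homology $\cM$ of $\CFL(W)$ has no torsion, so it embeds in its localization $U^{-1}S$. The formula for $H_W$ says exactly that
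\[
\cM=\frm^nS .
\]

\begin{lem}\label{lem:H}
If $B\to B'$ is a move of cost $k$, then $2H_{\Lambda(B,B')}(0,0)\le k$.
\end{lem}

\begin{proof}
We must find a nontorsion class in Alexander grading $(0,0)$ and Maslov grading $-k$. All maps below preserve the Alexander gradings.

For (M2), suppose that $mT$ is tied into the first component; the other case is symmetric. The link complex is $\Hom_{\F[U_1,V_1]}(\CFK(T),\CFL(W))$. The staircase has generators $x_0,\dots,x_n$, representing the monomials $U_1^aV_1^{n-a}$, and generators $y_1,\dots,y_n$, with $\partial y_a=U_1x_{a-1}+V_1x_a$. Send $x_a$ to a cycle representing $U_1^aV_1^{n-a}\in\cM$. The image of $\partial y_a$ is then a boundary, so this extends to a chain map of degree zero. After inverting the variables it represents $1\in U^{-1}S$, so it is nontorsion.

For (M1) let $I=R$, and for (M3) let $I=\frm_1^n\frm_2^n\subset R$. The tensor product over $\F$ of the complexes of the two local knots is a finite free resolution of $I$. So the link complex is quasi-isomorphic to $\Hom_R(\CFL(W),I)$, with Maslov grading lowered by one. It suffices to find a nontorsion class of grading $1-k$ in the homology of this Hom complex.

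The module $I/fI$ is the tensor product over $\F[U]$ of two free $\F[U]$-modules. It therefore has no torsion, and is identified with $IS\subset S$. We claim that
\begin{equation}\label{eq:inclusion}
U^{k/2}\cM\subset IS.
\end{equation}
For (M1) this is clear. For (M3), consider a monomial of degree $a$ in $U_1,V_1$ and degree $n-a$ in $U_2,V_2$. Its product with $(U_1V_1)^{\lceil(n-a)/2\rceil}(U_2V_2)^{\lceil a/2\rceil}$ lies in $I$. The two exponents add up to $(n+1)/2$ because $n$ is odd. This proves \eqref{eq:inclusion}.

Pull back the extension $0\to I\xrightarrow{f}I\to I/fI\to0$ along $U^{k/2}\colon\cM\to I/fI$. This gives a class $\theta\in\Ext^1_R(\cM,I)$ of internal degree $2-k$. A finite graded injective resolution of $I$ gives a spectral sequence
\[
E_2^p=\Ext^p_R(\cM,I)\ \Longrightarrow\ H_*\Hom_R(\CFL(W),I),
\]
in which internal degree $q$ in $\Ext^p$ contributes to grading $q-p$. All internal degrees are even, so $d_2=0$. Since $U_1$ is not a zero divisor on $\cM$, the Auslander--Buchsbaum formula shows that $\cM$ has projective dimension at most $3$. Hence $d_r\theta\in E_r^{1+r}=0$ for $r\geq3$. Thus $\theta$ survives to a class of grading $1-k$.

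Let $R'$ be $R$ with all the variables inverted. Over $R'$ the $E_2$ page is $\Ext^*_{R'}(R'/f,R')$. This is concentrated in $\Ext^1$, and $\theta$ generates it. So the class is nontorsion.
\end{proof}

The parity argument above is of the kind used to prove formality of the complexes of L-space links; compare \cite{CZZ}.

\subsection{Zero surgeries}

Let $Z$ be a closed 3-manifold with $H_1(Z)\cong\Z^2$. By \cite[Theorem~10.1]{OSProp},
\[
\HF^\infty(Z)\cong\textstyle\bigwedge^*H^1(Z;\F)\otimes\F[U,U^{-1}],
\]
with $H_1(Z)$ acting by contraction. Hence
\[
Q(Z):=\HF^-(Z)\big/\big(H_1(Z)\cdot\HF^-(Z)\big)
\]
is a finitely generated $\F[U]$-module of rank one. A class is nontorsion in $Q(Z)$ exactly when its image in $\HF^\infty(Z)$ has a nonzero $\bigwedge^2$ component.

\begin{lem}\label{lem:top}
If $B\to B'$ is a move of cost $k$, then $Q(Z(B,B'))$ contains a nontorsion element of grading $1-k$.
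\end{lem}

\begin{proof}
Write $\Lambda=\Lambda(B,B')=\Lambda_1\cup\Lambda_2$ and $Z=S^3_{0,0}(\Lambda)$. Each $\Lambda_j$ is $O$, $T$ or $mT$, and we first note that $A_0(\Lambda_j)$ has no torsion in even gradings. For $O$ and $T$ it has no torsion at all. For $mT$ the complex is a dual staircase, which has no nonzero boundaries in even gradings.

We use the link surgery formula of Manolescu and Ozsv\'ath \cite[Theorem~1.1 and Section~14]{MO}. In the torsion $\Spin^c$ structure, it computes $\HF^-(Z)$ from a square of complexes. The resulting spectral sequence has $E_1$ page
\[
A_{0,0}(\Lambda)\longrightarrow A_0(\Lambda_1)\oplus A_0(\Lambda_2)\longrightarrow\HF^-(S^3),
\]
where $A_{0,0}(\Lambda)$ is the homology of $\CFL(\Lambda)$ in Alexander grading $(0,0)$. Each edge map is a sum of two grading-preserving maps, both of which are isomorphisms after inverting $U$. The inclusion of the last vertex is the map induced by the surgery cobordism from $S^3$ to $Z$, which has degree $-1$. So the three terms are shifted in grading by $1$, $0$ and $-1$.

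By Lemma~\ref{lem:H} there is a nontorsion $\xi_0\in A_{0,0}(\Lambda)$ of even grading $-k$. Each component of $d_1\xi_0$ is a sum of two nontorsion elements of the same even grading. It is therefore torsion, and hence zero. The class $d_2\xi_0$ lies in a subquotient of the odd part of $\HF^-(S^3)$, so it too is zero. We obtain $\xi\in\HF^-(Z)$ of grading $1-k$ which projects to $\xi_0$.

After inverting $U$ each of the four vertices has rank one, and $\HF^\infty(Z)$ has rank four. So the last vertex injects into $\HF^\infty(Z)$. Its image lies in odd gradings. The image is annihilated by $H_1(Z)$, because the surgery cobordism is simply connected, so it is the $\bigwedge^0$ summand. The class $\xi$ also has odd grading, so it lies in $\bigwedge^0\oplus\bigwedge^2$. It does not lie in $\bigwedge^0$, since its projection $\xi_0$ is nontorsion. Thus $\xi$ is nontorsion in $Q(Z)$.
\end{proof}

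\section{Inequalities for correction terms}\label{sec:ineq}

\subsection{The effect of a move}

There are only finitely many moves in Definition~\ref{def:moves}. Fix an integer $c\geq 0$ such that $U^c$ annihilates the torsion submodule of $Q(Z(B,B'))$ for each of them. In particular, $c$ does not depend on $N$.

\begin{prop}\label{prop:move}
Let $B\to B'$ be a move of cost $k$. Suppose that $Y=M\cup E(B)$ is a $\Z/2$-homology sphere, and put $Y'=M\cup E(B')$. Then $Y'$ is a $\Z/2$-homology sphere, and
\[
d(Y)\le d(Y')+k,\qquad\dl_c(Y)\le\dl_c(Y')+k .
\]
\end{prop}

\begin{proof}
By the Mayer--Vietoris sequence, $Y$ and $Y'$ have the same homology. Write $E=E(B)$ and $Z=Z(B,B')$. Attach $E\times[-1,1]$ to $(Y\sqcup Z)\times[0,1]$ along $E\subset Y\times\{1\}$ and $-E\subset Z\times\{1\}$. The result is a cobordism $X_0$ from $Y\sqcup Z$ to $Y'$, homotopy equivalent to $Y\cup_EZ$.

The map $H_1(E)\to H_1(Z)$ is an isomorphism, and $H_2(E)=0$. It follows that $H_1(X_0)\cong H_1(Y)$ has odd order. It also follows that $H_2(X_0)$ is carried by $Z$, so that $\sigma(X_0)=0$. Every spin structure on $E$ extends over $Z$, so $X_0$ is spin.

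Give $E$ a handle decomposition with one 0-handle and no 3-handles. Then $X_0$ consists of a 1-handle joining $Y$ to $Z$, followed by a cobordism
\[
X\colon Y\#Z\to Y'
\]
made of 2-handles and 3-handles. We have $H_1(X)\cong H_1(X_0)$, and $\chi(X)=2$ because $\chi(E)=-1$. Let $F_X$ be the map induced by the spin structure. It has degree $-1$ and commutes with $\iota$. By \ref{F1} it vanishes on $H_1(Z)\cdot\HF^-(Y\#Z)$, since an odd multiple of every class in $H_1(Z)$ is null-homologous in $X$.

We claim that $F_X$ is surjective on $\HF^\infty$. Since $H_1(X;\F)=0$, two of the 2-handles have attaching circles which form a basis of $H_1(Y\#Z;\F)$. Attach these first. Each lowers $b_1$ by one, and the manifolds involved have $b_1\le2$ and hence standard $\HF^\infty$. So each induces a surjection on $\HF^\infty$ by \cite[Proposition~9.3]{OSAbs}. The rest of $X$ is a cobordism between rational homology spheres with $b_1=0$ and $\chi=0$. It is therefore a rational homology cobordism, and \ref{F2} proves the claim.

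For $\xi\in\HF^-(Z)$, use the K\"unneth map to define
\[
\Phi_\xi\colon\HF^-(Y)\to\HF^-(Y'),\qquad\Phi_\xi(x)=F_X(x\otimes\xi).
\]
This map has degree $\gr(\xi)-1$ and depends only on the class of $\xi$ in $Q(Z)$. By the claim, and since $Q(Z)$ has rank one, $\Phi_\xi$ is an isomorphism after inverting $U$ if and only if $\xi$ is nontorsion in $Q(Z)$. Take the class $\xi$ from Lemma~\ref{lem:top}. Then $\Phi_\xi$ has degree $-k$, which proves the inequality for $d$.

By \ref{F3} we have $\iota\Phi_\xi=\Phi_{\iota\xi}\,\iota$. So $\iota\xi$ is also nontorsion in $Q(Z)$. It has the same grading as $\xi$, so $\xi+\iota\xi$ is torsion in $Q(Z)$, and hence $U^c\Phi_{\iota\xi}=U^c\Phi_\xi$. If $x$ is nontorsion and $U^c\iota x=U^cx$, then $\Phi_\xi(x)$ is nontorsion and
\[
U^c\iota\,\Phi_\xi(x)=U^c\Phi_{\iota\xi}(\iota x)=U^c\Phi_\xi(\iota x)=U^c\Phi_\xi(x).
\]
This proves the inequality for $\dl_c$.
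\end{proof}

\subsection{Exchanging the signs of a surgery}

\begin{proof}[Proof of Proposition~\ref{prop:swap}]
Write
\[
Y^\pm=S^3_{-1,\pm1}(K_1\cup K_2),\qquad Y^0=S^3_{-1}(K_1),\qquad Y^*=S^3_{-1}(K_2).
\]
For a homogeneous element $y$ of an $\F[U]$-module of rank one, let $\veps(y)\in\F$ be $1$ if $y$ is nontorsion and $0$ otherwise. The function $\veps$ is additive in each grading. It is preserved by $\iota$, $v$ and $h$, and by the negative definite cobordism maps used below.

\emph{Step 1: an equivariant map from $Y^+$ to $Y^-$.}
We have $Y^\pm=Y^0_{\pm1}(K_2)$. So there are 2-handle cobordisms $X^+\colon Y^+\to Y^0$ and $X^-\colon Y^0\to Y^-$, each with intersection form $(-1)$. The knot $K_2\subset Y^0$ bounds a disk in each of them. The two disks form an embedded sphere of square $-2$ in $X^+\cup X^-$. Choose generators $\sigma^\pm\in H_2(X^\pm)$ so that this sphere represents $\sigma^+-\sigma^-$.

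Let $F_\pm$ and $G_\pm$ be the maps induced by $X^+$ and $X^-$, respectively, in the $\Spin^c$ structures whose Chern classes evaluate to $\pm1$ on the chosen generators. They have degree zero. The Dehn twist along the sphere is a diffeomorphism of $X^+\cup X^-$, supported near the sphere, which exchanges $\sigma^+$ and $\sigma^-$. Thus $G_-F_+=G_+F_-$ by diffeomorphism invariance, and so
\[
\iota\,G_-F_+=G_+F_-\,\iota=G_-F_+\,\iota .
\]
Choose a nontorsion $x\in\HF^-(Y^+)$ of grading $\dl(Y^+)$ with $\iota x=x$. Then $z=U^rG_-F_+(x)$ is nontorsion, is fixed by $\iota$, and has grading $\dl(Y^+)-2r$.

\emph{Step 2: the class $z$ comes from $Y^*$.}
Consider \eqref{eq:cone} for $K_1\subset S^3$. The image $\beta\in\bigoplus_s A_s(K_1)$ of $F_+(x)$ lies in the kernel of $\cD$. Hence $\veps(\beta_s)=\veps(\beta_{s+1})$ for all $s$. Since $\beta$ has finite support, every $\beta_s$ is torsion, and so $U^r\beta=0$. By exactness,
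\[
U^rF_+(x)=\sum_sP_s(\xi_s)\qquad\text{for some }\xi_s\in\HF^-(S^3).
\]
Let $P^*_s\colon\HF^-(Y^*)\to\HF^-(Y^-)$ be the maps in \eqref{eq:cone} for $K_1\subset Y^*$. Attaching the two $(-1)$-framed handles in the opposite order gives $G_-P_s=P^*_sG^*_-$, where $G^*_-\colon\HF^-(S^3)\to\HF^-(Y^*)$ is the corresponding 2-handle map for $K_2$. Setting $\zeta_s=G^*_-(\xi_s)$, we obtain
\[
z=\sum_sP_s^*(\zeta_s),\qquad\sum_s\veps(\zeta_s)=\veps(z)=1 .
\]

\emph{Step 3: a parity count.}
Since $\iota z=z$ and $\iota P^*_s=P^*_{-1-s}\iota$, we have
\[
\sum_sP^*_s(\zeta_s+\iota\zeta_{-1-s})=0.
\]
By exactness of \eqref{eq:cone} for $K_1\subset Y^*$, there are elements $\alpha_s\in A_s(K_1\subset Y^*)$, almost all zero, with
\[
\zeta_s+\iota\zeta_{-1-s}=v(\alpha_s)+h(\alpha_{s+1})\qquad\text{for all }s.
\]
Apply $\veps$ and sum over $s\geq0$. The left side gives $\sum_{s\in\Z}\veps(\zeta_s)=1$, and the right side telescopes to $\veps(\alpha_0)$. So $\alpha_0$ is nontorsion. As $v$ and $P_0^*$ have degree zero, $\alpha_0$ has the same grading as $z$. Therefore
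\[
\dl(Y^+)-2r\le d\big(A_0(K_1\subset Y^*)\big).
\]
Since $Y^*_p(K_1)=S^3_{p,-1}(K_1\cup K_2)$, the proposition follows from \eqref{eq:large}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We need one more fact, concerning the knots in Lemma~\ref{lem:moves}.

\begin{lem}\label{lem:knots}\leavevmode
\begin{enumerate}
\item $U$ annihilates the torsion submodule of $A_s(2NT)$ for every $s$.
\item The knot $K=2NT\,\#\,(4NT)_{4,-1}$ satisfies $-2V_0(K)\le-\frac{11}2nN+3$.
\end{enumerate}
\end{lem}

\begin{proof}
For $a>0$ the knot $aT$ is alternating, with $\tau=an$. By \cite{Pet}, its complex is the direct sum of the staircase of $T_{2,2an+1}$ and some squares with sides of length one. The homology of the staircase has no torsion, and the homology of each square is $\F$. This proves (1).

For (2) we use the invariant $\Upsilon$ of \cite{OSS}. It is additive, and satisfies $|\Upsilon_J(t)|\le t\,g_4(J)$ and $-2V_0(J)\le\Upsilon_J(t)$ for $0\le t\le1$. Also $\Upsilon_{T_{2,2b+1}}(t)=-bt$ in this range.

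Put $b=4nN$ and $J=T_{2,2b+1}$. By the first paragraph, $4NT$ and $J$ are $\nu^+$-equivalent. Satellite operations with nonzero winding number preserve this relation \cite{KP}. So $(4NT)_{4,-1}$ and $J_{4,-1}$ are $\nu^+$-equivalent, and have the same $\Upsilon$ \cite{HomSurvey}.

Tange \cite[Theorem~4]{Tange} proved that if $J$ is an L-space knot and $q\geq2p\,g(J)$, then
\[
\Upsilon_{J_{p,q}}(t)=\Upsilon_J(s)+\Upsilon_{T_{p,q}}(t),\qquad\text{where }s\in[0,2]\text{ and }s\equiv pt\pmod 2.
\]
Take $p=4$, $q=4\ell-1\geq8b$ and $t=3/4$, so that $s=1$. Four band moves change $J_{4,q}$ into the split union of $J_{4,-1}$ and the torus link $T_{4,4\ell}$. Three more change $T_{4,4\ell}$ into $T_{4,q}$, and one more forms the connected sum. So there is a genus four cobordism from $J_{4,q}$ to $J_{4,-1}\#T_{4,q}$. Hence
\[
\Upsilon_{J_{4,-1}}(\tfrac34)\le\Upsilon_{J_{4,q}}(\tfrac34)-\Upsilon_{T_{4,q}}(\tfrac34)+3=\Upsilon_J(1)+3=-4nN+3 .
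\]
Adding $\Upsilon_{2NT}(\frac34)=-\frac32nN$ proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Lemma~\ref{lem:symmetry}. For part (2), let $\Sigma'$ be the $(-1,+1,-1,+1)$-surgery on the link produced by the moves in Lemma~\ref{lem:moves}(1). We apply Proposition~\ref{prop:move} once for each move, and use \eqref{eq:dc} only at the two ends:
\begin{equation}\label{eq:step1}
\dl(\Sigma_N)\le\dl_c(\Sigma_N)\le\dl_c(\Sigma')+(n+1)N\le\dl(\Sigma')+(n+1)N+2c .
\end{equation}
Surgeries on concordant links are homology cobordant, so $\Sigma'$ is homology cobordant to
\[
S^3_{-1,+1}(K_1\cup K_2)\ \#\ S^3_{+1}\big((-4NT)_{4,1}\big).
\]
By \ref{F4}, the second summand has $\du=0$. By Lemma~\ref{lem:knots}(1), Proposition~\ref{prop:swap} applies to the first summand with $r=1$. Using \ref{F3}, we get for large odd $p$
\begin{equation}\label{eq:step2}
\dl(\Sigma')\le\dl\big(S^3_{-1,+1}(K_1\cup K_2)\big)\le d\big(S^3_{p,-1}(K_1\cup K_2)\big)-\frac{p-1}4+2 .
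\end{equation}
Now apply the inequality for $d$ in Proposition~\ref{prop:move} to the moves in Lemma~\ref{lem:moves}(2). With $K$ as in Lemma~\ref{lem:knots}, and using \eqref{eq:large},
\begin{equation}\label{eq:step3}
\begin{aligned}
d\big(S^3_{p,-1}(K_1\cup K_2)\big)-\frac{p-1}4&\le d(S^3_p(K))-\frac{p-1}4+4(n+1)N\\
&\le-\frac{11}2nN+3+4(n+1)N .
\end{aligned}
\end{equation}
Combining \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3}, and recalling that $n=11$, we find
\[
\dl(\Sigma_N)\le5(n+1)N-\frac{11}2nN+2c+5=-\frac N2+2c+5 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Since $\Sigma_N\cong-\Sigma_N$, each class $[\Sigma_N]$ has order at most two. It is nonzero once $N>2C$, because $\dl$ vanishes on the boundary of a homology ball. The classes $[\Sigma_N]$ span an $\F$-vector space in $\Theta^3_\Z$. Its image in $\frI$ is infinite, since $\dl$ takes infinitely many values on it. So some infinite subfamily of the $\Sigma_N$ has linearly independent images in $\frI$, and this subfamily spans the required subgroup.
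\end{proof}

We turn to splices. Let $\Sp(K_0,K_1)$ be the union of the exteriors of two knots in homology spheres, glued so that meridians and longitudes are exchanged. By \cite[Proposition~2.4]{HSZ}, the Type-2 symmetric splices are the manifolds $\Sp(K_0,K_1)$ in which one knot is positive amphichiral and the other is negative amphichiral.

\begin{lem}\label{lem:splice}
Let $K_0$ be any knot in an integer homology sphere $Y_0$, and let $K_1\subset S^3$ be negative amphichiral. Then there is a spin rational homology cobordism from $\Sp(K_0,K_1)$ to $Y_0$.
\end{lem}

\begin{proof}
By \cite[Theorem~A and the paragraph following it]{DLS}, $K_1$ is slice in a boundary connected sum of copies of Kawauchi's rational homology ball. By \cite[Theorem~1.1]{Lev}, this ball is the punctured sphere bundle $S(\gamma\oplus\R^2)$ over $\RP^2$, where $\gamma$ is the tautological line bundle. Its tangent bundle is stably the pullback of $4\gamma$, so it is spin. Thus there is an annulus $A$ from $K_1$ to the unknot in a spin rational homology cobordism $V$ from $S^3$ to itself. The Seifert framings at the two ends agree along $A$, since $H_2(V;\Q)=0$.

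Let $E_0$ be the exterior of $K_0$. Replace $\nu(A)=S^1\times D^2\times[0,1]$ by $E_0\times[0,1]$, matching the longitude of $K_0$ with the meridian of $A$, and the meridian of $K_0$ with the longitude of $A$. This gives a cobordism from $\Sp(K_0,K_1)$ to $Y_0$. The manifolds $E_0$ and $S^1\times D^2$ have the same homology, with the same map from the homology of the boundary torus. So the new cobordism is again a rational homology cobordism. A spin structure on the torus extends over either manifold exactly when it bounds on the longitude of $K_0$. So the new cobordism is also spin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:splices}]
Part (1) is Lemma~\ref{lem:splice} with $Y_0=S^3$, together with \ref{F2}. For part (2), take $N>2C$, and choose a $g$-invariant knot in $S^3$ which misses the axis and $L(N)$. Since $g$ acts freely on this knot, it preserves its orientation. So the knot determines a positive amphichiral knot $K_0\subset\Sigma_N$. Let $K_1\subset S^3$ be the figure-eight knot. Then $\Sp(K_0,K_1)$ is a Type-2 symmetric splice, and $\dl(\Sp(K_0,K_1))=\dl(\Sigma_N)<0$ by Lemma~\ref{lem:splice}.
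\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:involution}]
Let $\rho$ be the involution on $Y$. It has Lefschetz number $2$, so by Smith theory its fixed set is a 2-sphere or a pair of points. In the first case $Y\cong Y'\#-Y'$ for some $Y'$, and $Y$ bounds a homology ball.

In the second case, the involution $(y,t)\mapsto(\rho(y),-t)$ of $Y\times[-1,1]$ preserves orientation and has two fixed points. It lifts to the unique spin structure. The lift has square $+1$, since this is true of the lifts of $-I\in SO(4)$ to $\Spin(4)$. Remove invariant balls around the fixed points and take the quotient. We obtain a spin 4-manifold with $b_1=b_2=0$ whose boundary consists of $Y$ and two copies of $\RP^3$. Drilling out an arc gives a spin rational homology cobordism from $Y$ to the L-space $\RP^3\#\RP^3$. So the iota-complex of $Y$ is locally equivalent to the trivial complex shifted in grading by $d(Y)$. Finally, $d(Y)=0$ because $Y\cong-Y$.
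\end{proof}

\begin{thebibliography}{HHSZ20}

\bibitem[CZZ24]{CZZ} D.~Chen, I.~Zemke and H.~Zhou, \emph{L-space satellite operators and knot Floer homology}, arXiv:2412.05755.

\bibitem[CFT09]{CFT} T.~Cochran, S.~Friedl and P.~Teichner, \emph{New constructions of slice links}, Comment. Math. Helv. \textbf{84} (2009).

\bibitem[CHL09]{CHL} T.~Cochran, S.~Harvey and C.~Leidy, \emph{Knot concordance and higher-order Blanchfield duality}, Geom. Topol. \textbf{13} (2009).

\bibitem[DHST23]{DHST} I.~Dai, J.~Hom, M.~Stoffregen and L.~Truong, \emph{An infinite-rank summand of the homology cobordism group}, Duke Math. J. \textbf{172} (2023).

\bibitem[DL\c{S}25]{DLS} A.~Di Prisa, J.~Lee and O.~\c{S}avk, \emph{Every negative amphichiral knot is rationally slice}, arXiv:2509.21140.

\bibitem[FS90]{FS} R.~Fintushel and R.~Stern, \emph{Instanton homology of Seifert fibred homology three spheres}, Proc. London Math. Soc. \textbf{61} (1990).

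\bibitem[Fur90]{Furuta} M.~Furuta, \emph{Homology cobordism group of homology 3-spheres}, Invent. Math. \textbf{100} (1990).

\bibitem[GN15]{GN} E.~Gorsky and A.~N\'emethi, \emph{Lattice and Heegaard Floer homologies of algebraic links}, Int. Math. Res. Not. (2015).

\bibitem[HHSZ20]{HHSZ} K.~Hendricks, J.~Hom, M.~Stoffregen and I.~Zemke, \emph{Surgery exact triangles in involutive Heegaard Floer homology}, arXiv:2011.00113.

\bibitem[HMal24]{HMal} K.~Hendricks and A.~Mallick, \emph{A note on cables and the involutive concordance invariants}, arXiv:2409.02192.

\bibitem[HM17]{HM} K.~Hendricks and C.~Manolescu, \emph{Involutive Heegaard Floer homology}, Duke Math. J. \textbf{166} (2017).

\bibitem[HMZ18]{HMZ} K.~Hendricks, C.~Manolescu and I.~Zemke, \emph{A connected sum formula for involutive Heegaard Floer homology}, Selecta Math. \textbf{24} (2018).

\bibitem[HSZ24]{HSZ} K.~Hendricks, M.~Stoffregen and I.~Zemke, \emph{A note on the involutive invariants of splices}, arXiv:2406.02957.

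\bibitem[Hom17]{HomSurvey} J.~Hom, \emph{A survey on Heegaard Floer homology and concordance}, J. Knot Theory Ramifications \textbf{26} (2017).

\bibitem[Hom22]{HomICM} J.~Hom, \emph{Homology cobordism, knot concordance, and Heegaard Floer homology}, Proc. Int. Cong. Math. 2022, Vol.~4, 2740--2766.

\bibitem[KLT19]{KLT} \c{C}.~Karakurt, T.~Lidman and E.~Tweedy, \emph{Heegaard Floer homology and splicing homology spheres}, arXiv:1904.03777.

\bibitem[Kaw09]{Kaw} A.~Kawauchi, \emph{Rational-slice knots via strongly negative-amphicheiral knots}, Commun. Math. Res. \textbf{25} (2009).

\bibitem[KP18]{KP} M.~H.~Kim and K.~Park, \emph{An infinite-rank summand of knots with trivial Alexander polynomial}, J. Symplectic Geom. \textbf{16} (2018).

\bibitem[Lev22]{Lev} A.~S.~Levine, \emph{A note on rationally slice knots}, arXiv:2212.12951.

\bibitem[LiuB18]{LiuB} B.~Liu, \emph{Four genera of links and Heegaard Floer homology}, arXiv:1805.02122.

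\bibitem[LiuY17]{LiuY} Y.~Liu, \emph{L-space surgeries on links}, Quantum Topol. \textbf{8} (2017).

\bibitem[Man16]{ManTri} C.~Manolescu, \emph{Pin(2)-equivariant Seiberg--Witten Floer homology and the triangulation conjecture}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[Man18]{ManICM} C.~Manolescu, \emph{Homology cobordism and triangulations}, Proc. Int. Cong. Math. 2018.

\bibitem[MO10]{MO} C.~Manolescu and P.~Ozsv\'ath, \emph{Heegaard Floer homology and integer surgeries on links}, arXiv:1011.1317.

\bibitem[OSS17]{OSS} P.~Ozsv\'ath, A.~Stipsicz and Z.~Szab\'o, \emph{Concordance homomorphisms from knot Floer homology}, Adv. Math. \textbf{315} (2017).

\bibitem[OS03]{OSAbs} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. \textbf{173} (2003).

\bibitem[OS04]{OSProp} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. \textbf{159} (2004).

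\bibitem[OS06]{OSTri} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic triangles and invariants for smooth four-manifolds}, Adv. Math. \textbf{202} (2006).

\bibitem[OS08a]{OSInt} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Knot Floer homology and integer surgeries}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem[OS08b]{OSLinks} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks, link invariants and the multi-variable Alexander polynomial}, Algebr. Geom. Topol. \textbf{8} (2008).

\bibitem[Pet13]{Pet} I.~Petkova, \emph{Cables of thin knots and bordered Heegaard Floer homology}, Quantum Topol. \textbf{4} (2013).

\bibitem[\c{S}av24]{Savk} O.~\c{S}avk, \emph{A survey of the homology cobordism group}, Bull. Amer. Math. Soc. \textbf{61} (2024).

\bibitem[Sto17]{Sto} M.~Stoffregen, \emph{Manolescu invariants of connected sums}, Proc. London Math. Soc. \textbf{115} (2017).

\bibitem[Tan17]{Tange} M.~Tange, \emph{Upsilon invariants of L-space cable knots}, arXiv:1703.08828.

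\bibitem[Zem15]{ZemGraph} I.~Zemke, \emph{Graph cobordisms and Heegaard Floer homology}, arXiv:1512.01184.

\bibitem[Zem19]{ZemSum} I.~Zemke, \emph{Connected sums and involutive knot Floer homology}, Proc. London Math. Soc. \textbf{119} (2019).

\end{thebibliography}

\end{document}
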